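\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{mainprop}[theo]{Proposition}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\D{\mathcal D}
\newcommand\T{\mathcal T}
\newcommand\ep{\epsilon}
\DeclareMathOperator{\sech}{sech}

\title{\bf Global regularity and asymptotic profile for the equivariant Landau--Lifshitz--Gilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the energy-critical Landau--Lifshitz--Gilbert equation for $k$-equivariant maps from the plane to the sphere, with arbitrary positive damping. We first prove that no solution blows up in finite time when $k\ge2$, whatever its energy. We then show that every solution approaches a finite sum of harmonic maps, and that any number of them can occur. When $k\ge 3$, we find the asymptotic behavior of all the scales and all the phases. Large-data results of this kind were known for the harmonic map heat flow with a real-valued profile. Here the profile is complex-valued, so each harmonic map has a second neutral direction. We control it by a modulation technique with a nonlinear correction of the parameters.
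\end{abstract}

\section{Introduction}

\subsection{The problem and known results}

This paper deals with the Landau--Lifshitz--Gilbert equation
\begin{equation}\label{llg}
\left\{\begin{array}{l}
\partial_t u=\alpha\, u\times\Delta u+\beta\,(\Delta u+|\nabla u|^2u),\\
u(0)=u_0,
\end{array}\right.
\end{equation}
where $u(t):\R^2\to S^2\subset\R^3$, $\beta>0$ and $\alpha^2+\beta^2=1$. It is the basic model of ferromagnetism. For $\alpha=0$ it is the harmonic map heat flow. The energy
\begin{equation}\label{energy}
E(u)=\frac12\int_{\R^2}|\nabla u|^2\,dx\qquad\mbox{satisfies}\qquad \frac{d}{dt}E(u)=-\beta\int_{\R^2}|\partial_tu|^2\,dx,
\end{equation}
and it is invariant under the scaling of the equation.

We identify $\R^3$ with $\C\times\R$ and write $e_3=(0,1)$. Given an integer $k\ge1$, the map $u$ is \emph{$k$-equivariant} if
\begin{equation}\label{equiv}
u(t,re^{i\vartheta})=\big(e^{ik\vartheta}\psi(t,r),\,v_3(t,r)\big),\qquad \psi\in\C .
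\end{equation}
The flow preserves this class. Throughout, $u_0$ is $k$-equivariant and $\nabla u_0\in H^m(\R^2)$ for all $m$. Then (\ref{llg}) has a smooth solution on a maximal interval $[0,T)$, and $T$ can be finite only if energy concentrates at the origin (see Appendix \ref{app}). When $\alpha=0$, and only then, one may further restrict to real-valued $\psi$. This is the \emph{corotational} case, where (\ref{llg}) becomes a scalar equation with a comparison principle.

When $k=1$, finite time blow-up occurs. See Chang, Ding and Ye \cite{CDY}, Rapha\"el and Schweyer \cite{RS} and D\'avila, del Pino and Wei \cite{DPW} for $\alpha=0$. For $\alpha\ne0$, see Xu and Zhao \cite{XZ}, and the constructions without symmetry of Wei, Zhang and Zhou \cite{WZZ}.

When $k\ge2$, the formal analysis of van den Berg, Hulshof and King \cite{BHK}, extended to (\ref{llg}) by van den Berg and Williams \cite{BW}, indicates that concentration takes an infinite time. The corotational case is now well understood. After the global existence results of Guan, Gustafson and Tsai \cite{GGT} and Gustafson and Roxanas \cite{GR}, Jendrej and Lawrie \cite{JL} obtained the decomposition into bubbles. Kim and Merle \cite{KM} classified the dynamics for $k\ge3$, and Jeong and Kim \cite{JK} addressed $k=2$. Samuelian \cite{Sa} excluded finite time blow-up on the disk for all $k\ge2$.

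For complex-valued $\psi$, hence whenever $\alpha\neq0$, the global regularity results that we know of restrict the energy. Gustafson, Nakanishi and Tsai \cite{GNT} proved global existence and convergence for $k\ge3$ and data close to one harmonic map. Their results for $k=2$ are corotational. Bejenaru, Pillai and Tataru \cite{BPT} treated data close to one harmonic map for $k=2$ and $\beta=0$. Li and Zhao \cite{LZ} treated energies below that of the first harmonic map. We refer to the survey \cite{GGKT} for the general question of blow-up versus global regularity. Our purpose is to answer this question for all $k\ge2$, all $\beta>0$ and data of any size.

\subsection{Global regularity}

\begin{theo}\label{thglobal}{\bf (No blow-up in finite time)}
Let $k\ge2$ and $\beta>0$. Then every $k$-equivariant solution of (\ref{llg}) is global and smooth: $T=+\infty$.
\end{theo}

\noindent{\bf Remark:} The condition $k\ge2$ is sharp, by the blow-up results quoted above. The damping may be arbitrarily small, but our proof says nothing about $\beta=0$.

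\medskip
Our starting point is the work of Azaiez \cite{Az}, who extended the analysis of Merle and Zaag \cite{MZ} for the one-dimensional semilinear wave equation from real to complex values. Her argument has two steps. First, in a variable $\xi\in\R$ which makes the stationary equation autonomous, conservation of angular momentum forces finite energy solutions to have a constant phase. They thus form a two-parameter family. Second, the position and the phase are modulated together, so that their derivatives are \emph{quadratic} in the remainder. These derivatives are then integrable in time, and both parameters converge.

We apply this scheme in the variable
\[
\xi=k\log r,\qquad\mbox{that is}\qquad r=e^{\kappa\xi}\ \mbox{ with }\ \kappa=\frac1k .
\]
Blow-up means that a position tends to $-\infty$, so convergence of the positions excludes it. From now on, $v=(\psi,v_3)$ is a function of $(t,\xi)$, a prime denotes $\partial_\xi$, a dot denotes $d/dt$, and $\|\cdot\|_p$ is the norm of $L^p(\R,d\xi)$. Equation (\ref{llg}) becomes
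\begin{equation}\label{eqv}
\kappa^2r^2\,\partial_tv=\beta\,\T+\alpha\,v\times\T,\qquad \T=v''-(\psi,0)+e(v)v,
\end{equation}
where
\[
e(v)=|v'|^2+|\psi|^2\qquad\mbox{and}\qquad E(u)=\pi k\int_\R e(v)\,d\xi .
\]
Since $\T\cdot v=0$, we get from (\ref{eqv}) and (\ref{energy})
\begin{equation}\label{dissip}
|\T|=\kappa^2r^2|\partial_tv|\qquad\mbox{and}\qquad\int_0^T\|r\partial_tv\|_2^2\,dt<\infty .
\end{equation}
As $\psi\in C([0,T),H^1(\R))$, the limits $v(t,\pm\infty)$ belong to $\{e_3,-e_3\}$ and do not depend on $t$. The rotation $(\psi,v_3)\mapsto(\bar\psi,-v_3)$ preserves (\ref{eqv}) and exchanges the two poles.

\subsection{Asymptotic profile}

We begin with the stationary solutions. The following result is classical. We include its short proof by the angular momentum argument of \cite{Az}.

\begin{mainprop}\label{propstat}{\bf (The stationary solutions of finite energy)}
The solutions $v:\R\to S^2$ of $\T=0$ with $\int e(v)<\infty$ are $\pm e_3$ and the \emph{bubbles}
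\begin{equation}\label{defH}
H_{\sigma,\zeta}(\xi)=\big(e^{i\theta}\sech(\xi-a),\ \sigma\tanh(\xi-a)\big),\qquad\sigma=\pm1,\quad\zeta=a+i\theta\in\C .
\end{equation}
Each bubble satisfies $\int e(H_{\sigma,\zeta})=4$, so its energy is $4\pi k$.
\end{mainprop}

The \emph{scale} of a bubble is $\lambda=e^{\kappa a}$. We write $Q_{\sigma,\lambda,\theta}$ for the map on $\R^2$ which corresponds to $H_{\sigma,\zeta}$ through (\ref{equiv}).

\begin{theo}\label{thres}{\bf (Approaching the set of sums of bubbles)}
Let $k\ge2$, and let $u$ be a $k$-equivariant solution with $u_0(\infty)=e_3$. Then there exist an integer $J\ge0$ and functions $\lambda_j(t)>0$ and $\theta_j(t)\in\R$, $1\le j\le J$, of class $C^1$ for large $t$, such that, with $\sigma_j=(-1)^{j-1}$,
\[
\Big\|\nabla u(t)-\sum_{j=1}^J\nabla Q_{\sigma_j,\lambda_j(t),\theta_j(t)}\Big\|_{L^2(\R^2)}+\sum_{j=1}^{J-1}\frac{\lambda_{j+1}(t)}{\lambda_j(t)}\to0\quad\mbox{as }t\to\infty .
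\]
In particular, $E(u(t))\to4\pi kJ$.
\end{theo}

\noindent{\bf Remark:} For $\alpha=0$, a continuous in time decomposition without symmetry is due to Jendrej, Lawrie and Schlag \cite{JLS}.

\medskip
The next question is the behavior of the parameters. For $k\ge3$, it is universal.

\begin{theo}\label{thprofile}{\bf (Asymptotic profile)}
In Theorem \ref{thres}, assume that $k\ge3$ and $J\ge1$. Then there exist $L_1>0$ and $\theta_\infty\in\R$ such that, as $t\to\infty$,
\[
t^{\nu_j}\lambda_j(t)\to L_j\qquad\mbox{and}\qquad
e^{i\theta_j(t)}\to\begin{cases}e^{i\theta_\infty}&\mbox{if $j$ is odd},\\ -(\beta-i\alpha)\,e^{i\theta_\infty}&\mbox{if $j$ is even},\end{cases}
\]
where
\[
\nu_j=\frac12\Big(\frac{k}{k-2}\Big)^{j-1}-\frac12,\qquad L_j=\Big(\frac{\nu_jL_{j-1}^k}{c_k}\Big)^{\frac1{k-2}}\ \ (j\ge2),\qquad c_k=\frac{4k^2}\pi\sin\frac\pi k .
\]
\end{theo}

\noindent{\bf Remark:} Since $\nu_1=0$, the outermost bubble converges. The rates do not depend on $(\alpha,\beta)$, and in the corotational case we recover the theorem of Kim and Merle \cite{KM}. The precession appears only in the angle $\pi-\arctan(\alpha/\beta)$ between consecutive bubbles. The same angle was found formally in \cite{BW} at a blow-up point with $k=1$. For a related locking of the phases in the complex-valued wave equation, see Azaiez, Jendrej and Zaag \cite{AJZ}.

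\medskip
\noindent{\bf Remark:} For $k=2$, even $\lambda_1(t)$ need not converge, by \cite{GNT}. We do not classify the long-time rates in that case.

\medskip
Finally, all the cases in these theorems occur.

\begin{mainprop}\label{propexist}{\bf (Existence of solutions with any number of bubbles)}
For all $k\ge2$, $\beta>0$ and $J\ge0$, equation (\ref{llg}) has a $k$-equivariant solution with exactly $J$ bubbles in Theorem \ref{thres}.
\end{mainprop}

Three difficulties are absent from \cite{Az}. First, several bubbles interact. We bound their interaction by the dissipation, in the spirit of Topping's repulsion estimates \cite{To} and of \cite{KM}. For this we use the first-order (Bogomolny) factorization which also underlies \cite{GNT}.

Second, the neutral directions decay slowly, so that the parameters must be corrected before their derivatives become quadratic. Corrections which are linear in the remainder were introduced in \cite{GNT} and \cite{KM}. Since the equation for $\zeta$ involves a one-form which is not closed, we use a nonlinear correction instead, defined by an ordinary differential equation in $\xi$ (Proposition \ref{propcorr}).

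Third, when $k=2$ the energy does not control this correction, and we need an $L^1$ bound (Lemma \ref{lemL1}). The maximum principle is never used.

\bigskip
The plan is the following.\\
Section \ref{secstat} proves Proposition \ref{propstat} and shows that the solution is nearly stationary at each scale.\\
Section \ref{seclin} describes the neutral directions of a bubble and factorizes the equation around it.\\
Section \ref{secmod} introduces the modulation parameters and derives their equations.\\
Section \ref{sectrap} proves Theorems \ref{thglobal}, \ref{thres} and \ref{thprofile}, and Proposition \ref{propexist}.

\section{Characterization of the stationary solutions in the logarithmic variable}\label{secstat}

\begin{proof}[Proof of Proposition \ref{propstat}]
A direct computation shows that the bubbles solve $\T=0$ and that $e(H_{\sigma,\zeta})=2\sech^2(\xi-a)$.

Conversely, let $v$ be a solution of finite energy. It is smooth, by the equation. Since $\psi''=(1-e(v))\psi$, the angular momentum $\operatorname{Im}(\bar\psi\psi')$ is constant. Since $(|v'|^2-|\psi|^2)'=2v'\cdot\T=0$, so is $|v'|^2-|\psi|^2$. Both quantities are integrable, hence both vanish.

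If $\psi$ has a zero, then $v'$ vanishes at that point, and $v\equiv\pm e_3$ by uniqueness for the differential equation. Otherwise, the phase of $\psi$ is constant. Then $|v'|^2=v_3'^2/(1-v_3^2)$, so $v_3'=\sigma(1-v_3^2)$ with a fixed sign $\sigma$. This gives (\ref{defH}).
\end{proof}

\begin{lem}\label{lemcomp}{\bf (All limits are stationary)}
Let $t_n\to T$ and $\xi_n\in\R$. If $T<\infty$, assume that $\xi_n\to-\infty$. Then a subsequence of $v(t_n,\xi_n+\cdot)$ converges locally uniformly to $\pm e_3$ or to a bubble.
\end{lem}

\begin{proof}
Let $r_n=e^{\kappa\xi_n}$. Set $I_n=[t_n-r_n^2,t_n]$ if $T<\infty$, and $I_n=[t_n,t_n+r_n^2]$ if $T=\infty$. By (\ref{dissip}), $\eta_n=\int_{I_n}\|r\partial_tv\|_2^2\,dt\to0$. Choose $s_n\in I_n$ such that $r_n^2\|r\partial_tv(s_n)\|_2^2\le\eta_n$, and let $v_n=v(s_n,\xi_n+\cdot)$.

By (\ref{dissip}), $\T(s_n,\xi_n+\cdot)\to0$ in $L^2_{loc}$. As the energy is bounded, $v_n'$ is bounded in $L^2$ and $v_n''$ is bounded in $L^1_{loc}$. A subsequence of $v_n$ therefore converges in $H^1_{loc}$, and its limit is a stationary solution of finite energy. Moreover, for every $K$,
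\[
\|v(t_n,\xi_n+\cdot)-v_n\|_{L^2(-K,K)}\le\frac{C_K}{r_n}\int_{I_n}\|r\partial_tv\|_2\,dt\le C_K\sqrt{\eta_n}\to0 .
\]
Since $v(t_n,\xi_n+\cdot)$ is bounded in $H^1(-K,K)$, it converges uniformly on $[-K,K]$ to the same limit. Proposition \ref{propstat} identifies this limit.
\end{proof}

\section{The equation around a non constant stationary solution}\label{seclin}

In this section, $H=H_{\sigma,\zeta}$, $y=\xi-a$ and $S=\sech y$. The dot product is extended bilinearly to $\C^3$. We write $A\lesssim B$ for $A\le CB$.

\subsection{The neutral directions}

We gather the two neutral directions in one complex vector field, with two normalizations:
\[
X=\partial_aH+i\,\partial_\theta H\in\C^3,\qquad Y=e^{-\bar\zeta}X .
\]
The leading term of $Y$ at $+\infty$ does not depend on $\zeta$. This gives the extra decay in (iii) below.

\begin{lem}\label{lemX}{\bf (Properties of the neutral directions)}
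Let $V\in\R^3$.\\
(i) We have $|X|=\sqrt2\,S$, $H\cdot X=0$ and $(H\times V)\cdot X=i\sigma\,V\cdot X$. If $\zeta$ depends on $t$, then $\partial_tH\cdot X=S^2\dot\zeta$.\\
(ii) For $y\ge0$, $V\cdot X=2e^{-y}e^{-i\theta}(V_1+iV_2)+O(e^{-2y}|V|)$.\\
(iii) For all $y$, $|\partial_aY|+|\partial_\theta Y|\lesssim e^{-a}S\min(1,e^{-y})$.
\end{lem}

\begin{proof}
We have $\partial_aH=SE_1$ and $\partial_\theta H=SE_2$, where $E_1=(e^{i\theta}\tanh y,-\sigma S)$ and $E_2=(ie^{i\theta},0)$. These real vectors form an orthonormal basis of $H^\perp$, with $H\times E_1=\sigma E_2$ and $H\times E_2=-\sigma E_1$. This gives (i).

With $W=e^{-i\theta}(V_1+iV_2)$, we have
\[
V\cdot X=S\,(\tanh y\,\operatorname{Re}W+i\operatorname{Im}W)-\sigma S^2V_3,
\]
which gives (ii). The same formula shows that $V\cdot Y=2e^{-\xi}(V_1+iV_2)+e^{-a}\,V\cdot\Psi(y,\theta)$, where $\Psi$ and its first derivatives are $O(e^{-2y})$ for $y\ge0$. This gives (iii) for $y\ge0$. For $y\le0$, it suffices to note that $X$ and its derivatives are $O(S)$.
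\end{proof}

\subsection{Factorization into first-order equations}

Let $n(v)=e_3-v_3v$, so that $|n(v)|=|\psi|$. The bubbles of orientation $\sigma$ solve $H'=\sigma n(H)$. For a smooth map $v:\R\to S^2$, we set
\[
q=q^\sigma=v'-\sigma n(v),\qquad g=v-H .
\]
Note that $q\cdot v=0$ and
\begin{equation}\label{bogo}
e(v)=|q^\sigma|^2+2\sigma v_3'=\tfrac12\big(|q^+|^2+|q^-|^2\big).
\end{equation}

\begin{lem}\label{lemfact}{\bf (Equations for $q$ and $g$)}
Almost everywhere on $\R$,
\begin{align}
\big|\,|q|'-\sigma v_3|q|\,\big|&\le|\T|,\label{odeq}\\
\big|\,|g|'+\tfrac\sigma2(v_3+H_3)|g|\,\big|&\le|q|,\label{odeg}\\
\big|\T\cdot X-(q\cdot X)'\big|&\lesssim S\,(|q|^2+|g|^2).\label{flux}
\end{align}
\end{lem}

\begin{proof}
Since $-(\psi,0)=v_3n(v)-|\psi|^2v$, we have $\T=v''+v_3n(v)+|v'|^2v$. Differentiating $q$ and using $q\cdot v'=|v'|^2-\sigma v_3'$, we get
\begin{equation}\label{Tq}
\T=q'-\sigma v_3q+(q\cdot v')\,v .
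\end{equation}
The product of (\ref{Tq}) with $q$ gives (\ref{odeq}). Next, $g'=q+\sigma(n(v)-n(H))$ and
\[
g\cdot(n(v)-n(H))=-(v_3+H_3)(1-v\cdot H)=-\tfrac12(v_3+H_3)|g|^2,
\]
which gives (\ref{odeg}).

Finally, differentiating $H'=\sigma n(H)$ with respect to the parameters, we get $X'=-\sigma(X_3H+H_3X)$. Since $q\cdot H=-q\cdot g$ and $v\cdot X=g\cdot X$, the product of (\ref{Tq}) with $X$ reads
\[
\T\cdot X=(q\cdot X)'-\sigma X_3\,(q\cdot g)-\sigma g_3\,(q\cdot X)+(q\cdot v')(g\cdot X).
\]
As $|v'|\le1+|q|$ and $|g|\le2$, this gives (\ref{flux}).
\end{proof}

\section{Modulation near a sum of stationary solutions}\label{secmod}

Let $k\ge2$, and let $u$ be a solution with maximal time $T$. We treat finite and infinite $T$ together, with the following conventions.

\medskip
\noindent- If $T=\infty$, we assume that $v(t,+\infty)=e_3$ and we set $\xi_0=+\infty$.

\noindent- If $T<\infty$, then (\ref{dissip}) and the energy bound show that $v(t)$ converges locally uniformly on $\R$, as $t\to T$, to a map $v(T)$ of finite energy. After exchanging the poles if necessary, $v(T,-\infty)=e_3$. We fix $\xi_0\in\R$ such that $v_3(T,\xi)\ge\frac9{10}$ for $\xi\le\xi_0$.

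\medskip
\noindent In both cases, we set $r_0=e^{\kappa\xi_0}\in(0,\infty]$ and
\begin{equation}\label{defD}
\D(t)=\|r\partial_tv(t)\|_2+\frac1{r_0},\qquad\mbox{so that}\qquad\|\T/r\|_2\le\D\quad\mbox{and}\quad\int_0^T\D^2\,dt<\infty .
\end{equation}
We fix a smooth nonincreasing function $\chi_*$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, and we set $\chi=\chi_*(\cdot-\xi_0)$. Thus $\chi\equiv1$ if $T=\infty$.

Constants may depend on the solution, but not on time, and $o(1)$ refers to $t\to T$. The letter $f$ denotes nonnegative functions of $(t,\xi)$, which may change from line to line, such that
\[
\|f(t)\|_2+\|f(t)\|_\infty\lesssim\D(t).
\]

\subsection{A modulation technique}

Fix a nonnegative function $\varphi\in C_c^\infty(-1,1)$ which is not identically zero.

\begin{prop}\label{propmod}{\bf (Modulation of the positions and the phases)}
There exist $t_0<T$, an integer $J\ge0$ and functions $\zeta_j=a_j+i\theta_j\in C^1([t_0,T),\C)$, $1\le j\le J$, with the following properties. Here $\sigma_j=(-1)^{j-1}$, $\lambda_j=e^{\kappa a_j}$, and $H_j$, $S_j$, $X_j$, $q_j$, $g_j$ are the objects of Section \ref{seclin} associated with $(\sigma_j,\zeta_j)$.\\
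(i) We have $a_j-a_{j+1}\to\infty$. If $T<\infty$, then $a_1\to-\infty$.\\
(ii) For every $K$, $\sup_{|\xi-a_j|\le K}|g_j|\to0$.\\
(iii) If $\xi\le\xi_0$ and $|\xi-a_j|\ge1$ for all $j$, then $|v_3(t,\xi)|>\frac12$.\\
(iv) We have
\begin{equation}\label{orth}
\int\varphi(\xi-a_j)\,g_j\cdot X_j\,d\xi=0\qquad\mbox{and}\qquad|\dot\zeta_j|\lesssim\frac{\D}{\lambda_j}.
\end{equation}
\end{prop}

\begin{proof}
Let $Z(t)=\{\xi\le\xi_0:|v_3(t,\xi)|\le\frac12\}$. These sets are bounded, locally uniformly in $t<T$. If $T<\infty$, then $\sup Z(t)\to-\infty$ by the choice of $\xi_0$. Hence Lemma \ref{lemcomp} shows that, around any point of $Z(t)$, the map $v(t)$ is $o(1)$-close to a bubble on an interval whose radius tends to infinity. The center of this bubble is at distance at most $\operatorname{artanh}\frac12+o(1)<\frac34$ from the point.

By (i) of Lemma \ref{lemX}, the differential of
\[
\zeta\mapsto\int\varphi(\xi-a)\,(v-H_{\sigma,\zeta})\cdot X\,d\xi
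\]
at a point where $v=H_{\sigma,\zeta}$ is multiplication by $-\int\varphi\sech^2\ne0$. So, if $v$ is $o(1)$-close to $H_{\sigma,\zeta_*}$ for $|\xi-a_*|\le2$, this function has exactly one zero in a fixed small neighborhood of $\zeta_*$. This zero is nondegenerate and equals $\zeta_*+o(1)$.

Fix a small $\eta>0$. Let $P(t)$ be the set of $(\sigma,\zeta)\in\{\pm1\}\times\C/2\pi i\mathbb Z$ such that $a<\xi_0$, the above integral vanishes, and $|v(t)-H_{\sigma,\zeta}|<\eta$ on $[a-1,a+1]$. The center of any element of $P(t)$ lies in $Z(t)$. By the two previous paragraphs, for $t$ close to $T$:

- the elements of $P(t)$ satisfy (ii);

- the distance between the centers of two distinct elements tends to infinity;

- every point of $Z(t)$ is at distance less than $1$ from a center.

\noindent In particular, $P(t)$ is finite. Each element continues locally as a $C^1$ curve, by the implicit function theorem. Such a curve cannot stop before $T$, in either time direction within $[t_0,T)$: it stays locally bounded, and the open conditions defining $P(t)$ hold with a margin. Thus $P(t)$ consists of a fixed number $J$ of curves, which we order by decreasing centers and lift to $\C$. This gives (i)--(iii).

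By (iii), $v_3$ is positive between $a_1+1$ and $\xi_0$, and has a constant sign on each interval $[a_{j+1}+1,a_j-1]$. Hence $\sigma_j=(-1)^{j-1}$. Finally, differentiating the orthogonality condition and using (ii), we get
\[
\dot\zeta_j\int\varphi\sech^2=\int\varphi(\xi-a_j)\,\partial_tv\cdot X_j\,d\xi+o(|\dot\zeta_j|).
\]
The last integral is $O(\D/\lambda_j)$, and (iv) follows.
\end{proof}

We increase $t_0$ below whenever needed. We also set $a_0=\xi_0$, $a_{J+1}=-\infty$ and
\[
\ep_j=e^{-(a_j-a_{j+1})}=\Big(\frac{\lambda_{j+1}}{\lambda_j}\Big)^k\quad(1\le j\le J-1),\qquad\ep_0=\ep_J=0 .
\]
When the index $j$ is fixed, $y$ stands for $\xi-a_j$. Since $k\ge2$, we have
\begin{equation}\label{rS}
r^2S_j=\lambda_j^2\,e^{2\kappa y}\sech y\le2\lambda_j^2 .
\end{equation}

\subsection{Control of the remainder by the dissipation}

\begin{prop}\label{proprem}{\bf (Estimates at a fixed time)}\\
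(i) If $J=0$, then $e(v)\le r^2f^2$ for $\xi\le\xi_0$.\\
(ii) For $1\le j\le J-1$, we have $\ep_j\lesssim\lambda_{j+1}\D$.\\
(iii) For $1\le j\le J$ and $a_{j+1}\le\xi\le a_{j-1}$, we have
\[
|q_j|+|g_j|\lesssim\ep_{j-1}e^{y}+\ep_je^{-y}+rf .
\]
(iv) For $1\le j\le J$, we have
\[
\D\,\|\chi\,rS_jg_j\|_2\lesssim\mathcal E_j:=\lambda_j^2\D^2+\ep_{j-1}^{2-2\kappa}.
\]
\end{prop}

\begin{proof}
We estimate $q_j$ first, then the interactions, and finally $g_j$.

\medskip
{\bf Step 1: Estimate of $q_j$.} By (\ref{odeq}), for all $\xi$ and $\xi'$,
\begin{equation}\label{duhq}
|q^\sigma(\xi)|\le e^{\int_{\xi'}^\xi\sigma v_3}\,|q^\sigma(\xi')|+\Big|\int_{\xi'}^\xi e^{\int_s^\xi\sigma v_3}\,|\T(s)|\,ds\Big| .
\end{equation}
Since $1-|v_3|\le|\psi|^2$, the integral of $1-|v_3|$ is bounded by the energy. The sign of $v_3$ is given by Proposition \ref{propmod}. Therefore
\begin{equation}\label{expo}
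\int_s^\xi\sigma_jv_3=\begin{cases}\xi-s+O(1)&\mbox{if }s,\xi\in[a_j,a_{j-1}+1],\\ s-\xi+O(1)&\mbox{if }s,\xi\in[a_{j+1}-1,a_j].\end{cases}
\end{equation}
By (\ref{bogo}), every interval of length $1$ contains a point $\xi'$ where $|q_j(\xi')|\lesssim1$. Also, since $\kappa<1$, Young's inequality gives
\begin{equation}\label{young}
\int_\R e^{-|\xi-s|}\,r(s)\,|F(s)|\,ds\le r(\xi)f(\xi)\qquad\mbox{whenever }\|F\|_2\lesssim\D .
\end{equation}
We apply (\ref{duhq}) with $\xi'\in[a_{j-1},a_{j-1}+1]$, and then with $\xi'\in[a_{j+1}-1,a_{j+1}]$. If an endpoint is infinite, we let $\xi'$ tend to it. Using (\ref{young}) with $F=\T/r$, we obtain
\begin{equation}\label{estq}
|q_j|\lesssim\ep_{j-1}e^y+rf\ \mbox{ on }[a_j,a_{j-1}],\qquad|q_j|\lesssim\ep_je^{-y}+rf\ \mbox{ on }[a_{j+1},a_j].
\end{equation}
For $j=1$ and $\xi_0<\infty$, we used that the boundary term $e^{\xi-\xi_0}=r\,r_0^{-1}e^{(1-\kappa)(\xi-\xi_0)}$ is of the form $rf$ for $\xi\le\xi_0$.

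If $J=0$, then $v_3>\frac12$ for $\xi\le\xi_0$. Integrating $q^+$ from the right and $q^-$ from the left in the same way, we get $|q^\pm|\le rf$. Then (i) follows from (\ref{bogo}).

\medskip
{\bf Step 2: Estimate of the interactions.} Let $2\le j\le J$. The second estimate in (\ref{estq}) gives $|q_j(a_j)|\lesssim\ep_j+\lambda_j\D$. We apply (\ref{duhq}) with $\xi'=a_j$. For $\xi\in[a_{j-1},a_{j-1}+1]$, this gives
\[
|q_j(\xi)|\lesssim\frac1{\ep_{j-1}}\Big(|q_j(a_j)|+\int_{a_j}^\infty e^{a_j-s}|\T(s)|\,ds\Big)\lesssim\frac{\ep_j+\lambda_j\D}{\ep_{j-1}} .
\]
On this interval, $v-H_{j-1}\to0$ uniformly, and $H_{j-1}$ has the opposite orientation to $H_j$. Hence the integral over this interval of the third component of $q_j$ tends to $2\sigma_{j-1}\tanh1\neq0$. It follows that $\ep_{j-1}\lesssim\ep_j+\lambda_j\D$. Since $\ep_J=0$ and $\lambda_{j+1}\le\lambda_j$, a descending induction gives (ii).

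\medskip
{\bf Step 3: Estimate of $g_j$.} By (\ref{estq}) and (ii), $|q_j|\lesssim\lambda_j\D$ for $|y|\le1$. Let $\tilde H=H_{\sigma_j,\tilde\zeta}$ be the bubble such that $\tilde H(a_j)=v(a_j)$, with $\tilde\zeta=\zeta_j+o(1)$. By (\ref{odeg}) applied to $\tilde H$, we have $|v-\tilde H|\lesssim\lambda_j\D$ for $|y|\le1$. Then (\ref{orth}) gives
\[
(\tilde\zeta-\zeta_j)\int\varphi\sech^2+O(|\tilde\zeta-\zeta_j|^2)=\int\varphi(y)\,(\tilde H-H_j)\cdot X_j\,d\xi=O(\lambda_j\D).
\]
Hence $|g_j(a_j)|\lesssim|\tilde\zeta-\zeta_j|\lesssim\lambda_j\D$. We integrate (\ref{odeg}) from $a_j$, using (\ref{expo}), which also holds with $H_j$ in place of $v$. On $[a_{j+1},a_{j-1}]$, this gives
\[
|g_j(\xi)|\lesssim e^{-|y|}\lambda_j\D+\Big|\int_{a_j}^\xi e^{-|\xi-s|}\,|q_j(s)|\,ds\Big| .
\]
The first term is of the form $rf$. With (\ref{estq}) and (\ref{young}), we get (iii).

Since $|g_j|\le2$, we deduce that $|g_j|\lesssim\min(1,\ep_{j-1}e^y)+\ep_je^{-y}+rf$ for all $\xi\le\xi_0$. Using (\ref{rS}), we find
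\[
\|\chi\,rS_jg_j\|_2\lesssim\lambda_j\ep_{j-1}^{1-\kappa}+\lambda_j\ep_j+\lambda_j^2\D .
\]
We multiply by $\D$ and use (ii) to obtain (iv).
\end{proof}

\subsection{Projection on the neutral directions}

In the rest of this section, we assume that
\begin{equation}\label{cases}
\mbox{either}\quad k\ge3\mbox{ and }1\le j\le J,\qquad\mbox{or}\quad k=2\mbox{ and }j=1\le J .
\end{equation}
In both cases, $\ep_{j-1}^{2-2\kappa}=o(1)\,\ep_{j-1}$.

\begin{lem}\label{lemforce}{\bf (The force on a bubble)}
Under (\ref{cases}),
\[
\int\chi\,\T\cdot X_j\,d\xi=8\ep_{j-1}\big(e^{i(\theta_{j-1}-\theta_j)}+o(1)\big)+O\big(\ep_j+\lambda_j^2\D^2\big).
\]
\end{lem}

\begin{proof}
If $j=1$, let $\tilde\chi=\chi$. If $j\ge2$, fix $K\ge1$ and let $\tilde\chi=\chi_*(\cdot-a_{j-1}+K)$. In the latter case, the Cauchy--Schwarz inequality gives
\[
\int|\chi-\tilde\chi|\,|\T|\,S_j\le C_K\D\lambda_j\ep_{j-1}^{1-\kappa}\le\lambda_j^2\D^2+o(1)\,\ep_{j-1}.
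\]
If $j<J$, the region $\xi\le a_{j+1}$ contributes $O(\D\lambda_{j+1}\ep_j)=O(\lambda_j^2\D^2)$.

On the region $\xi\ge a_{j+1}$, we use (\ref{flux}) and integrate by parts. By Proposition \ref{proprem}, the boundary term at $a_{j+1}$ is $O(\ep_j(1+\lambda_{j+1}\D))=O(\ep_j+\lambda_j^2\D^2)$, and the boundary terms at infinite endpoints vanish. By the same proposition and (\ref{rS}),
\[
\int_{a_{j+1}}^\infty\tilde\chi\,S_j\,(|q_j|^2+|g_j|^2)\,d\xi\lesssim e^{-K}\ep_{j-1}+\ep_j+\lambda_j^2\D^2,
\]
with a constant independent of $K$. It remains to compute $-\int\tilde\chi'\,q_j\cdot X_j$.

If $j=1$, this term vanishes when $\xi_0=\infty$. Otherwise, it is bounded by $Cr_0\D(\lambda_1/r_0)^k\lesssim\lambda_1^2\D^2$.

If $j\ge2$, we translate by $a_{j-1}$. Then $q_j-2H_{j-1}'$ is bounded in $L^2$, and it tends to $0$ weakly in $L^2_{loc}$ by (ii) of Proposition \ref{propmod}. On the support of $\tilde\chi'$, the $\C$-component of $2H_{j-1}'$ is $4e^{i\theta_{j-1}}e^{\xi-a_{j-1}}(1+O(e^{-K}))$. Since $e^{-y}=\ep_{j-1}e^{a_{j-1}-\xi}$, item (ii) of Lemma \ref{lemX} gives
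\[
-\int\tilde\chi'\,q_j\cdot X_j\,d\xi=8\ep_{j-1}\big(e^{i(\theta_{j-1}-\theta_j)}+O(e^{-K})+o(1)\big).
\]
We conclude by letting $t\to T$ and then $K\to\infty$.
\end{proof}

\subsection{Correction of the parameters}

The bound on $\dot\zeta_j$ in (\ref{orth}) is only linear in $\D$. We now correct $\zeta_j$ so that the error becomes quadratic. The size of the correction is measured by
\[
\delta_j(t)=\frac1{\lambda_j^2}\int\chi\,r^2S_j\,|g_j|\,d\xi=\int\chi\,e^{2\kappa y}\sech y\,|g_j|\,d\xi .
\]
If $k\ge3$, the weight $e^{2\kappa y}\sech y$ is integrable, so $\delta_j\to0$ by dominated convergence. We set
\[
\gamma_j=\beta+i\sigma_j\alpha,\qquad m_k=\kappa^2\int_\R e^{2\kappa y}\sech^2y\,dy=\frac{2\pi}{k^3\sin(\pi/k)}=\frac{8}{kc_k}.
\]

\begin{prop}\label{propcorr}{\bf (Equations for the corrected parameters)}
Assume (\ref{cases}). If $k=2$, assume also that $\delta_1$ is bounded. Then there exists $\hat\zeta_j\in C^1([t_0,T),\C)$ such that $|\hat\zeta_j-\zeta_j|\lesssim\delta_j$ and
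\begin{equation}\label{eqcorr}
\lambda_j^2\,\frac{d\hat\zeta_j}{dt}=kc_k\,\ep_{j-1}\big(\gamma_je^{i(\theta_{j-1}-\theta_j)}+o(1)\big)+O\big(\ep_j+\lambda_j^2\D^2\big).
\end{equation}
\end{prop}

\begin{proof}
We drop the index $j$, and we introduce
\[
A(\zeta)=m_k\,e^{2\kappa\operatorname{Re}\zeta}\,e^{-\bar\zeta},\qquad b(t,\xi)=\kappa^2\chi\,r^2\,g\cdot Y .
\]
Thus $|A(\zeta)|=m_k\lambda^2e^{-a}$ and $\|b\|_1\lesssim\delta\,|A(\zeta)|$. Since $r\partial_tv$ is continuous in $L^2$, we have $b\in C^1([t_0,T),L^1(\R))$.

\medskip
{\bf Step 1: Projection of the equation.} By (i) of Lemma \ref{lemX},
\begin{equation}\label{bt}
\partial_tb=\kappa^2\chi\,r^2\big(\partial_tv\cdot Y-e^{-\bar\zeta}S^2\dot\zeta+g\cdot\partial_tY\big).
\end{equation}
Let $w=r|\partial_tv|+\D\,e^{\kappa y}\min(1,e^{-y})$, so that $\|w\|_2\lesssim\D$. We consider the three terms of (\ref{bt}) in turn.

\noindent- By (\ref{eqv}) and (i) of Lemma \ref{lemX},
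\[
\kappa^2r^2\partial_tv\cdot X=\gamma\,\T\cdot X+\alpha\,(g\times\T)\cdot X=\gamma\,\T\cdot X+O(rS|g|w).
\]
- We have $\kappa^2e^{-\bar\zeta}\int r^2S^2=A(\zeta)$. By (\ref{orth}), the error due to the cut-off satisfies
\[
|\dot\zeta|\int(1-\chi)\,r^2S^2\lesssim\lambda\D\,(\lambda/r_0)^{2k-2}\lesssim\lambda^2\D^2 .
\]
- By (iii) of Lemma \ref{lemX} and (\ref{orth}), $r^2|g|\,|\partial_tY|\lesssim e^{-a}\,rS|g|w$.

\noindent We integrate (\ref{bt}) and use (iv) of Proposition \ref{proprem}. This gives
\begin{equation}\label{step1}
A(\zeta)\dot\zeta+\int_\R\partial_tb\,d\xi=e^{-\bar\zeta}\Big(\gamma\int\chi\,\T\cdot X\,d\xi+O(\mathcal E)\Big).
\end{equation}
From (\ref{bt}) and (\ref{rS}), we also have $|\partial_tb|\lesssim|A(\zeta)|\,w/r$. By Young's inequality,
\begin{equation}\label{tail}
\int_\xi^\infty|\partial_tb|\le|A(\zeta)|\,\frac{f(\xi)}{r(\xi)} .
\end{equation}

\medskip
{\bf Step 2: Definition of the correction.} For each $t$, let $\xi\mapsto\mu(t,\xi)\in\C$ solve
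\begin{equation}\label{odemu}
A(\mu)\,\partial_\xi\mu=b,\qquad\mu(t,-\infty)=\zeta(t),
\end{equation}
and define $\hat\zeta(t)=\mu(t,+\infty)$. If $k\ge3$, then $\delta$ is small, so the solution exists on $\R$ and stays close to $\zeta$. If $k=2$, then $|A|$ is constant and $1/A$ is globally Lipschitz, so the solution again exists on $\R$. In both cases, $\mu$ is a $C^1$ function of $t$ with values in $C([-\infty,+\infty])$, and
\begin{equation}\label{close}
|\mu-\zeta|\lesssim\delta,\qquad|A(\zeta)|\lesssim|A(\mu)|\lesssim|A(\zeta)| .
\end{equation}

\medskip
{\bf Step 3: Derivative of the corrected parameter.} Let
\[
\Omega(t,\xi)=A(\mu)\,\partial_t\mu+\int_\xi^\infty\partial_tb .
\]
Then $\Omega(-\infty)$ is the left-hand side of (\ref{step1}), and $\Omega(+\infty)=A(\hat\zeta)\,d\hat\zeta/dt$. Differentiating (\ref{odemu}) in time, we get
\[
\partial_\xi\Omega=\partial_\xi\big(A(\mu)\big)\,\partial_t\mu-\partial_t\big(A(\mu)\big)\,\partial_\xi\mu .
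\]
Since $|\nabla A|\lesssim|A|$, it follows from (\ref{odemu}), (\ref{close}) and (\ref{tail}) that
\[
|\partial_\xi\Omega|\lesssim|b|\,|\partial_t\mu|\lesssim\frac{|b|}{|A(\zeta)|}\,|\Omega|+\frac{|b|f}{r}.
\]
The integral of $|b|/|A(\zeta)|$ is $O(\delta)$, hence bounded. By (iv) of Proposition \ref{proprem},
\[
\int\frac{|b|f}r\,d\xi\lesssim e^{-a}\int\chi\,rS|g|f\,d\xi\lesssim e^{-a}\mathcal E .
\]
Gronwall's lemma now gives
\[
|\Omega(+\infty)-\Omega(-\infty)|\lesssim\delta\,|\Omega(-\infty)|+e^{-a}\mathcal E .
\]
We insert (\ref{step1}) and Lemma \ref{lemforce}, and we divide by $A(\hat\zeta)$. If $k\ge3$, then $\delta=o(1)$ and $A(\hat\zeta)=m_k\lambda^2e^{-\bar\zeta}(1+o(1))$, which gives (\ref{eqcorr}). If $k=2$, then $\ep_{j-1}=0$ and (\ref{eqcorr}) is only an upper bound, which follows from (\ref{close}).
\end{proof}

\section{Trapping of the parameters}\label{sectrap}

We keep the conventions of Section \ref{secmod}. We show that the outermost position stays bounded, first for $k\ge3$ and then for $k=2$ and $T<\infty$. Afterwards, we derive the main results.

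\subsection{The case $k\ge3$}\label{subk3}

Assume that $J\ge1$. Since $\hat\zeta_j-\zeta_j\to0$, equation (\ref{eqcorr}) remains true if all the parameters in it are computed from the $\hat\zeta_j$. In this subsection and in the proof of Theorem \ref{thprofile}, we make this replacement and omit the hats. Let
\[
h_j=kc_k\,\ep_{j-1}\quad(1\le j\le J+1),\qquad\phi_j=\arg\gamma_j+\theta_{j-1}-\theta_j\quad(2\le j\le J),\qquad\phi_1=0 .
\]
Then $h_1=h_{J+1}=0$, and (\ref{eqcorr}) becomes
\begin{equation}\label{toda}
\lambda_j^2\dot\zeta_j=h_j\big(e^{i\phi_j}+o(1)\big)+O\big(h_{j+1}+\lambda_j^2\D^2\big),\qquad1\le j\le J .
\end{equation}
The term $h_{j+1}$ is the force exerted by the inner bubbles. We claim that it is negligible on average.

\begin{lem}\label{lemdecouple}{\bf (Decoupling from the inner bubbles)}
Let $1\le l\le J$ and $s_l(t)=\int_{t_0}^th_l\lambda_l^{-2}\,dt'$. Then, as $t_1\to T$ and uniformly in $t_2\in(t_1,T)$,
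\begin{equation}\label{decouple}
\int_{t_1}^{t_2}\big|\dot\zeta_l-\dot s_l\,e^{i\phi_l}\big|\,dt\le o(1)\,\big(1+s_l(t_2)-s_l(t_1)\big).
\end{equation}
In particular, $\zeta_1(t)$ has a finite limit as $t\to T$.
\end{lem}

\begin{proof}
By (\ref{toda}) and (\ref{defD}), it suffices to bound $\int_{t_1}^{t_2}h_{l+1}\lambda_l^{-2}\,dt$ by the right-hand side of (\ref{decouple}). We may thus assume that $l<J$.

For $j\ge2$, let $G_j=\lambda_j^2\cos\phi_j$. Then
\[
\dot G_j=2\kappa\lambda_j^2\,\dot a_j\cos\phi_j+\lambda_j^2\,(\dot\theta_j-\dot\theta_{j-1})\sin\phi_j .
\]
We use (\ref{toda}) for $j$ and for $j-1$. Since $2\kappa\cos^2\phi_j+\sin^2\phi_j\ge2\kappa$ and $\lambda_j=o(\lambda_{j-1})$, we get
\[
\dot G_j\ge\kappa h_j-Ch_{j+1}-o(1)\,h_{j-1}-C\lambda_j^2\D^2 .
\]
Fix $M>2C/\kappa$ and let $G=\lambda_l^{-2}\sum_{j>l}M^jG_j$. Then $G\to0$. We sum the above inequalities, and we use (\ref{toda}) again to differentiate $\lambda_l^{-2}$. For some $c>0$, we obtain
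\[
\dot G\ge c\,\frac{h_{l+1}}{\lambda_l^2}-o(1)\,\frac{h_l}{\lambda_l^2}-C\D^2 .
\]
Integration over $[t_1,t_2]$ gives the required bound. Since $s_1\equiv0$, (\ref{decouple}) shows that $\dot\zeta_1$ is integrable up to $T$.
\end{proof}

\subsection{The case $k=2$}

For $k=2$, the weight in $\delta_1$ does not decay as $y\to+\infty$. We therefore need $\psi$ to be bounded in $L^1$, whereas the energy bounds it only in $L^2$.

\begin{lem}\label{lemL1}{\bf (An $L^1$ bound outside the outermost bubble)}
If $k=2$, $T<\infty$ and $J\ge1$, then $\delta_1$ is bounded on $[t_0,T)$.
\end{lem}

\begin{proof}
Write $a=a_1$, $\lambda=\lambda_1$ and $y=\xi-a$, so that $r^2=\lambda^2e^y$. On $[a+1,\xi_0]$, we have $v_3>\frac12$, and we use the stereographic coordinate $z=\psi/(1+v_3)$. Let
\[
\tilde z=\big(1-\chi_*(y-2)\big)\,\chi\,z .
\]
Since $|g_1|\lesssim|z|+S_1$ on $[a+1,\xi_0]$, we have $\delta_1\lesssim1+\|\tilde z\|_1$. We bound $\|\tilde z\|_1$ by Duhamel's formula.

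\medskip
{\bf Step 1: The source term.} Let $\gamma=\beta+i\alpha$ and
\[
\mathcal L=\frac4{r^2}(\partial_\xi^2-1)=\partial_r^2+\frac1r\partial_r-\frac4{r^2}.
\]
In the coordinate $z$, equation (\ref{eqv}) reads
\[
\partial_tz=\gamma\mathcal Lz-\frac{8\gamma}{r^2}\,\frac{\bar z\,(z'^2-z^2)}{1+|z|^2}.
\]
We have $|\psi|\le S_1+|g_1|$ and $|v'|\le|q_1|+|\psi|$. Thus Proposition \ref{proprem} gives $|z|+|z'|\lesssim e^{-y}+rf$ on $[a+1,\xi_0]$. As $|z|\le1$, the nonlinear term is $O(\lambda^{-2}e^{-3y}+f^2)$.

The inner cut-off produces terms supported in $1\le y\le2$, of size $\lambda^{-2}(1+\lambda\D)+|\dot a|\lesssim\lambda^{-2}+\D^2$. The outer cut-off produces terms supported in $[\xi_0-1,\xi_0]$, of size $r_0^{-2}(1+r_0\D)\lesssim\D^2$. Therefore $F=\partial_t\tilde z-\gamma\mathcal L\tilde z$ satisfies
\begin{equation}\label{source}
|F|\lesssim\lambda^{-2}e^{-3y}\,{\bf 1}_{y\ge0}+F_1,\qquad\mbox{with }\|F_1\|_1\lesssim\D^2 .
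\end{equation}

\medskip
{\bf Step 2: The linear flow.} If $W$ is a radial function on $\R^6$, then $\mathcal L(r^2W)=r^2\Delta W$, and $\|r^2W\|_1$ is a constant multiple of $\int_{\R^6}|W|\,|x|^{-4}dx$. The kernel of $e^{\gamma s\Delta}$ on $\R^6$ has modulus $(4\pi s)^{-3}e^{-\beta|x|^2/(4s)}$. The convolution of this Gaussian with $|x|^{-4}$ is $O(\min(|x|^{-4},s^{-2}))$. Hence, for any function $F$ and any $s>0$,
\begin{equation}\label{kernel}
\|e^{\gamma s\mathcal L}F\|_1\lesssim\int|F|\,\min\Big(1,\frac{r^4}{s^2}\Big)\,d\xi .
\end{equation}

\medskip
{\bf Step 3: Conclusion.} Since $r^4=\lambda^4e^{2y}$, Duhamel's formula, (\ref{source}) and (\ref{kernel}) give
\[
\|\tilde z(t)\|_1\lesssim\|\tilde z(t_0)\|_1+\int_{t_0}^t\D^2\,dt'+\int_{t_0}^t\frac{\lambda(t')^2}{(\lambda(t')^2+t-t')^2}\,dt' .
\]
By (\ref{orth}), $|\dot\lambda|\lesssim\D$, so $\dot\lambda\in L^2(t_0,T)$. In particular, $|\lambda(t)-\lambda(t')|\lesssim\sqrt{t-t'}$, and thus $\lambda(t')^2+t-t'\gtrsim\lambda(t)^2+t-t'$. By Hardy's inequality, the last integral is at most a constant times
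\[
\int_{t_0}^t\frac{\lambda(t)^2\,dt'}{(\lambda(t)^2+t-t')^2}+\int_{t_0}^t\Big(\frac{\lambda(t)-\lambda(t')}{t-t'}\Big)^2dt'\le1+4\int_{t_0}^T\dot\lambda^2\,dt' .
\]
This bound does not depend on $t$.
\end{proof}

\subsection{Global regularity}

\begin{proof}[Proof of Theorem \ref{thglobal}]
Assume that $T<\infty$, and apply Proposition \ref{propmod}. We write $E(u,B)$ for the energy of $u$ in a set $B$, and $B_\rho$ for the disk of radius $\rho$ centered at the origin.

\medskip
\noindent- {\it Case $J=0$.} By (i) of Proposition \ref{proprem}, $E(u(t),B_\rho)\lesssim\rho^2\D(t)^2$ for $\rho\le r_0$. By the local energy inequality (\ref{local}),
\[
\sup_{t\le t'<T}E(u(t'),B_{\rho/2})\lesssim\rho^2\D(t)^2+\frac{T-t}{\rho^2}.
\]
Since $\D^2$ is integrable, there exist $t_n\to T$ such that $(T-t_n)\D(t_n)^2\to0$. Take $t=t_n$ and $\rho^2=\sqrt{T-t_n}/\D(t_n)$, which is at most $r_0^2$ for large $n$. The right-hand side then tends to $0$. This contradicts the blow-up criterion (\ref{criterion}).

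\medskip
\noindent- {\it Case $J\ge1$ and $k\ge3$.} By Lemma \ref{lemdecouple}, $a_1$ is bounded. This contradicts (i) of Proposition \ref{propmod}.

\medskip
\noindent- {\it Case $J\ge1$ and $k=2$.} If $J=1$, then $\ep_1=0$. If $J\ge2$, then $\ep_1=\lambda_2^2/\lambda_1^2$, and (ii) of Proposition \ref{proprem} gives
\[
\frac{\ep_1}{\lambda_1^2}=\Big(\frac{\ep_1}{\lambda_2}\Big)^2\lesssim\D^2 .
\]
By Lemma \ref{lemL1}, Proposition \ref{propcorr} applies with $j=1$. It yields $|\hat\zeta_1-\zeta_1|\lesssim1$ and $|d\hat\zeta_1/dt|\lesssim\D^2$. So $a_1$ is bounded, and we reach the same contradiction.
\end{proof}

\subsection{Convergence to the profile}

From now on, $T=\infty$ and $\xi_0=+\infty$.

\begin{proof}[Proof of Theorem \ref{thres}]
We use the parameters of Proposition \ref{propmod}. Let us first show that
\begin{equation}\label{upper}
\lim_{t\to\infty}\int e(v(t))\,d\xi\le4J .
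\end{equation}
The limit exists by (\ref{energy}), so we may work along a sequence. Choose $t_n\to\infty$ with $t_n\D(t_n)^2\to0$. Then choose $\rho_n$ with $t_n/\rho_n^2\to0$ and $\rho_n\D(t_n)\to0$. By (\ref{local}),
\[
E(u(t_n),\R^2\setminus B_{2\rho_n})\le E(u_0,\R^2\setminus B_{\rho_n})+Ct_n/\rho_n^2\to0 .
\]
If $J=0$, then (\ref{upper}) follows from (i) of Proposition \ref{proprem}. Otherwise, let $I_j$ be the interval of those $\xi$ for which $r\le2\rho_n$ and the nearest center is $a_j(t_n)$. By (\ref{bogo}) and (iii) of Proposition \ref{proprem}, at time $t_n$ we have
\[
\int_{I_j}e(v)\le4+\int_{I_j}|q_j|^2\le4+C\big(\ep_{j-1}+\ep_j+\rho_n^2\D^2\big)=4+o(1).
\]
This proves (\ref{upper}).

Let $\langle\cdot,\cdot\rangle$ be the bilinear form associated with the nonnegative quadratic form $\int e(\cdot)$. By (i) and (ii) of Proposition \ref{propmod} and the energy bound, as $t\to\infty$ we have $\langle v,H_j\rangle\to4$, and $\langle H_i,H_j\rangle\to0$ for $i\ne j$. Hence
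\[
\int e\Big(v-\sum_jH_j\Big)=\int e(v)-4J+o(1).
\]
By (\ref{upper}), this quantity tends to $0$, which is the assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thprofile}]
We use the notation of Subsection \ref{subk3}. By Lemma \ref{lemdecouple}, $\lambda_1\to L_1>0$ and $\theta_1\to\theta_\infty$. Let $2\le l\le J$, and assume by induction that $\theta_{l-1}$ converges and that $t^{\nu_{l-1}}\lambda_{l-1}\to L_{l-1}$.

Since $\lambda_l=o(\lambda_1)$, we have $a_l\to-\infty$. By (\ref{decouple}), this forces $s_l\to\infty$. As $\dot s_l>0$, we may use $s=s_l$ as the time variable.

\medskip
{\bf Step 1: The phase.} Let $\Lambda>0$. By (\ref{decouple}) and the convergence of $\theta_{l-1}$, we have, as $s\to\infty$ and uniformly in $s'\in[s,s+\Lambda]$,
\begin{equation}\label{approx}
\phi_l(s')=\phi_l(s)-\int_s^{s'}\sin\phi_l+o(1),\qquad a_l(s')=a_l(s)+\int_s^{s'}\cos\phi_l+o(1).
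\end{equation}
Fix $\eta\in(0,1)$. There exists $\Lambda$ such that every solution of $d\phi/ds=-\sin\phi$ with $\cos\phi(0)\ge-1+\eta$ satisfies $\cos\phi(\Lambda)\ge\frac12$ and $\int_0^\Lambda\cos\phi\ge2$. By (\ref{approx}) and Gronwall's lemma, for all large $s$,
\[
\cos\phi_l(s)\ge-1+\eta\quad\Longrightarrow\quad\cos\phi_l(s+\Lambda)\ge0\ \mbox{ and }\ a_l(s+\Lambda)\ge a_l(s)+1 .
\]
If the hypothesis held for one large $s$, iteration would give $a_l(s+n\Lambda)\to+\infty$, which is impossible. Hence $e^{i\phi_l}\to-1$. So $\theta_l$ converges, and $\lim e^{i\theta_l}=-\gamma_l\lim e^{i\theta_{l-1}}$. Since $\gamma_2=\beta-i\alpha$ and $\gamma_j\gamma_{j+1}=1$, these are the limits in the statement.

\medskip
{\bf Step 2: The scale.} By Step 1 and (\ref{decouple}), as $s'\to\infty$ and uniformly in $s\ge s'$,
\[
a_l(s')-a_l(s)=s-s'+o(1)\,(1+s-s').
\]
Since $\lambda_l^{2-k}=e^{-(1-2\kappa)a_l}\to\infty$, dominated convergence gives
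\[
\int_0^s\lambda_l(s')^{2-k}\,ds'\sim\frac{\lambda_l(s)^{2-k}}{1-2\kappa}.
\]
On the other hand, $\lambda_l^{2-k}\,ds=kc_k\,\lambda_{l-1}^{-k}\,dt$. Therefore
\[
\lambda_l(t)^{2-k}\sim(k-2)\,c_k\int_{t_0}^t\lambda_{l-1}^{-k}\,dt'\sim\frac{(k-2)\,c_k}{1+k\nu_{l-1}}\,L_{l-1}^{-k}\;t^{1+k\nu_{l-1}} .
\]
As $1+k\nu_{l-1}=(k-2)\nu_l$, this means that $t^{\nu_l}\lambda_l\to L_l$. The induction is complete.
\end{proof}

\subsection{Solutions with a prescribed number of bubbles}

A topological argument was used in \cite{BW} to show that some solution in a suitable family blows up in finite or infinite time. By Theorem \ref{thglobal}, the flow is now a global homotopy, and a variant of that argument prescribes the number of bubbles.

\begin{proof}[Proof of Proposition \ref{propexist}]
Stationary solutions give $J=0$ and $J=1$. Let $J\ge2$, and let $M$ be large. For $\Theta=(\theta_2,\dots,\theta_J)$ in the torus $\mathbb T^{J-1}$ and $\theta_1=0$, set
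\[
U_\Theta=e_3+\sum_{j=1}^J\big(H_{\sigma_j,\,-jM+i\theta_j}-\sigma_je_3\big).
\]
As $M\to\infty$, $|U_\Theta|\to1$ uniformly, and the energy of $U_\Theta/|U_\Theta|$ tends to $4\pi kJ$ uniformly in $\Theta$. We take $M$ so large that this energy is less than $4\pi k(J+1)$. Let $v_\Theta$ be the global solution with this initial datum. Its limits are $e_3$ at $+\infty$ and $(-1)^Je_3$ at $-\infty$.

On the manifold $\mathcal O=\mathbb T^{J-1}\times\{\xi_1>\dots>\xi_{J-1}\}$, of dimension $2(J-1)$, define
\[
\Phi_t(\Theta,\xi_1,\dots,\xi_{J-1})=\big(v_\Theta(t,\xi_j)\big)_{j}\in(S^2)^{J-1},\qquad\mbox{and let}\qquad p=\big((-1)^je_3\big)_{j}.
\]

\medskip
{\bf Step 1: The initial degree.} A zero of $\sum_le^{i\theta_l}\sech(\xi+lM)$ lies at distance less than $1$ from one of the $J-1$ midpoints $-(j+\frac12)M$, since elsewhere one term dominates the sum. Near the $j$-th midpoint, $U_\Theta$ is close to $(-1)^je_3$. So $\Phi_0=p$ requires $\xi_j=-(j+\frac12)M+x_j$ with $|x_j|<1$. After multiplication by $\frac12e^{M/2}$, the equations become
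\[
e^{i\theta_j+x_j}+e^{i\theta_{j+1}-x_j}+O(e^{-M})=0,\qquad1\le j\le J-1,
\]
where the error is measured in $C^1$. The limiting system has the single solution $x_j=0$, $\theta_{j+1}=\theta_j+\pi$, and it is nondegenerate. Hence, for large $M$, the point $p$ has exactly one preimage under $\Phi_0$, and this preimage is nondegenerate.

\medskip
{\bf Step 2: Propagation in time.} The map $(t,\Theta,\xi)\mapsto v_\Theta(t,\xi)$ is continuous on $[0,\infty)\times\mathbb T^{J-1}\times[-\infty,+\infty]$. When $\Phi_t=p$, the values of $v_\Theta(t)$ at $+\infty,\xi_1,\dots,\xi_{J-1},-\infty$ alternate between the two poles. So, for bounded $t$, the preimages of $p$ stay in a compact subset of $\mathcal O$. By homotopy invariance of the degree modulo $2$, the equation $\Phi_t=p$ has a solution for every $t$.

By (\ref{bogo}), $e(v)\ge2|v_3'|$. For such a solution, the energy of $v_\Theta(t)$ is therefore at least $4\pi kJ$. Thus, for each $t$, the set of $\Theta$ whose energy at time $t$ is at least $4\pi kJ$ is compact and nonempty. These sets decrease with $t$, so they have a common point. The limiting energy of the corresponding solution lies in $[4\pi kJ,4\pi k(J+1))$. By Theorem \ref{thres}, this solution has exactly $J$ bubbles.
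\end{proof}

\appendix
\section{Basic properties of the flow}\label{app}

We recall the standard local theory. It is due to Struwe \cite{St} for $\alpha=0$, and to Guo and Hong \cite{GH} and Harpes \cite{Ha} for all $\beta>0$. See \cite{LZ} for maps defined on the plane.

\begin{prop}{\bf (The Cauchy problem)}
Let $u_0:\R^2\to S^2$ satisfy $\nabla u_0\in H^m$ for all $m$. Then (\ref{llg}) has a unique maximal solution such that $u-u_0\in C^1([0,T),H^m)$ for all $m$. It depends continuously on $u_0$ and satisfies (\ref{energy}). Moreover, there exists $\ep_*>0$ such that, if $T<\infty$, then
\[
\limsup_{t\to T}\ \sup_{x\in\R^2}E(u(t),B_\rho(x))\ge\ep_*\qquad\mbox{for all }\rho>0 .
\]
\end{prop}

By uniqueness, equivariance is preserved. The energy density of an equivariant map is radial, so $E(u,B_\rho(x))\lesssim E(u)\,\rho/|x|$. Hence, for equivariant solutions,
\begin{equation}\label{criterion}
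T<\infty\quad\Longrightarrow\quad\limsup_{t\to T}E(u(t),B_\rho)\ge\ep_*\ \mbox{ for all }\rho>0 .
\end{equation}
Finally, let $\eta$ be a smooth function on $\R^2$ which is bounded together with its gradient. Since $\partial_tu\cdot\Delta u=\beta|\partial_tu|^2$, an integration by parts gives the local energy inequality
\begin{equation}\label{local}
\frac d{dt}\,\frac12\int|\nabla u|^2\eta^2=-\beta\int|\partial_tu|^2\eta^2-2\int\eta\,\partial_tu\cdot(\nabla\eta\cdot\nabla u)\le\frac2\beta\,E(u_0)\,\|\nabla\eta\|_{L^\infty}^2 .
\end{equation}

\end{document}
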